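\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,latexsym}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ft}{\mathbb F_2}
\newcommand{\cL}{\mathcal L}
\title{On rational words and surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A group-word $w$ is rational if, in every finite group $G$, the equations $w=g$ and $w=g^e$ have equally many solutions whenever $e$ is prime to $|G|$. Guralnick and Shumyatsky proved that such words are concise in residually finite groups and gave a sufficient condition for rationality. We determine all rational words. They are the words represented by a power of one of the circles in a complex obtained by gluing compact surfaces to circles along their boundaries. Equivalently, the associated JSJ decomposition has no rigid vertex. It follows that rationality is decidable, that almost all words are not rational, and that a weakly rational word need not be rational.
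\end{abstract}
\maketitle

Let $F$ be the free group on $x_1,\dots,x_k$ and let $w\in F$ be a group-word. For an element $g$ of a finite group $G$, write $\nu_w(g)$ for the number of $k$-tuples in $G$ at which $w$ takes the value $g$. Following Guralnick and Shumyatsky \cite{GS}, we call $w$ {\it rational} if $\nu_w(g)=\nu_w(g^e)$ for all $G$, all $g\in G$ and all $e$ prime to $|G|$. It is {\it weakly rational} if these two numbers always vanish together. Thus $w$ is rational precisely when $\nu_w$ is always a rational linear combination of irreducible characters. The relation between $\nu_w$ and characters was also studied by Amit and Vishne \cite{AV}.

These notions were introduced in connection with P.~Hall's problem on conciseness. Recall that $w$ is concise in a class of groups if it generates a finite verbal subgroup in every member of the class in which it has finitely many values. Ivanov \cite{Iv} found a word that is not concise in the class of all groups. The problem for residually finite groups is open (see \cite{AS}), but it has a positive answer for weakly rational words \cite[Lemma 2]{GS}. So it is natural to ask which words are rational. The commutator is rational by a formula of Frobenius (see also Honda \cite{Ho}). If $w$ is rational, then so are $w^n$ and $[w,x_0]$, where $x_0$ is a new variable \cite{GS}. In the other direction, it was noted in \cite{GS} that a theorem of Lubotzky \cite{Lu} produces words that are not rational.

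The purpose of this article is to answer the question completely. Take finitely many circles and finitely many compact connected surfaces with boundary, orientable or not. Glue every boundary component to one of the circles by a covering map, so as to obtain a connected complex $S$. We say that $w$ is of {\it surface type} if, for some such $S$, there is an isomorphism of $\pi_1(S)$ onto a free factor of $F$ taking a power of one of the circles to a conjugate of $w$. We will show that {\it a word is rational if and only if it is of surface type} (Theorem \ref{main}). We do not classify the weakly rational words, and we do not settle the conciseness problem for residually finite groups.

\begin{lemma}\label{easy}
Every word of surface type is rational.
\end{lemma}
\begin{proof}
Let $G$ be finite and let $e$ be prime to $|G|$. Let $\Sigma$ be a compact connected surface with $b$ suitably oriented boundary loops. By the formulae of Frobenius and Frobenius--Schur (see \cite{LS}), the number of homomorphisms $\pi_1(\Sigma)\to G$ taking these loops into conjugacy classes $D_1,\dots,D_b$ is
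$$
n_\Sigma=|G|^{s-1}|D_1|\cdots|D_b|\sum_\chi \iota_\chi\,\frac{\chi(D_1)\cdots\chi(D_b)}{\chi(1)^{s+b-2}} .
$$
If $\Sigma$ is orientable, then $s$ is twice the genus and $\iota_\chi=1$. Otherwise $s$ is the number of cross-caps and $\iota_\chi$ is the $s$th power of the indicator of $\chi$. Galois conjugation shows that $n_\Sigma$ is unchanged when every $D_j$ is replaced by $D_j^e$.

Now let $S$ be a complex as above. Prescribe a class $C_i$ for its $i$th circle. A boundary loop $\beta$ that covers this circle with degree $d$ is then assigned the class $D_\beta=C_i^d$. Choose a base point on each circle and in each surface. A homomorphism from the fundamental groupoid on these points to $G$ consists of an element for each circle, a homomorphism for each surface, and a conjugating element for each $\beta$. Hence, up to a fixed power of $|G|$, the number of homomorphisms $\pi_1(S)\to G$ with the prescribed classes is
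$$
\prod_i|C_i|\cdot\prod_\Sigma n_\Sigma\cdot\prod_\beta |G|/|D_\beta| .
$$
This is unchanged when every $C_i$ is replaced by $C_i^e$. Summing over the choices of classes, we see that a given power of a circle is sent into $g^G$ as often as into $(g^e)^G$. Passing from a free factor to $F$ only multiplies these numbers by a power of $|G|$.
\end{proof}

For example, if $u$ and $v$ are words of surface type in disjoint variables, then $uv$ is of surface type. So is
$$
u^{a_0}(u^{a_1})^{t_1}\cdots(u^{a_r})^{t_r},
$$
where the $t_i$ are new variables. For non-trivial $u,v$ and non-zero $a_i$ one simply attaches a sphere with holes, whose last boundary component is glued to a new circle. The word $[u,x_0]$ is a special case.

The converse of Lemma \ref{easy} takes up most of the article. Rationality provides automorphisms of the profinite completion $\widehat F$ that raise $w$ to arbitrary powers $e\in\widehat\Z^\times$. If $w$ is not of surface type, we find non-commuting elements $a,b$ such that these automorphisms, roughly speaking, also raise $a$, $b$ and $[a,b]$ to the power $e$. Modulo the third term of a lower central series this gives $e^2=e$.

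Assume from now on that $w\ne1$. A bar over a subgroup denotes its closure in $\widehat F$. A subgroup of finite index in $F$ will be called {\it invariant} if its closure is characteristic in $\widehat F$. Every subgroup of finite index contains an invariant one. Let $\Theta$ be the group of automorphisms $\theta$ of $\widehat F$ such that $\theta(w)=w^{e(\theta)}$ for some $e(\theta)\in\widehat\Z^\times$. For invariant $N$, let $\Theta_N$ consist of the elements of $\Theta$ acting trivially on $\widehat F/\overline N$. We regard the ring $\Z_2$ of $2$-adic integers as a direct factor of $\widehat\Z$, and we write $g_2$ for the $2$-part of $g\in\widehat F$. The argument in the next lemma is known (cf.\ \cite{HMP}).

\begin{lemma}\label{auto}
If $w$ is rational and $N$ is invariant, then there is $\theta\in\Theta_N$ such that the component of $e(\theta)$ in $\Z_2$ is not $1$.
\end{lemma}
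\begin{proof}
Fix $e\in\widehat\Z^\times$. Induction on the order of a finite group $G$ shows that the epimorphisms $F\to G$ with $w\mapsto g$ are as numerous as those with $w\mapsto g^e$. Take $G=F/M$ with $M$ invariant, and $g=wM$. We obtain an endomorphism of $\widehat F$ that is surjective modulo $\overline M$ and takes $w$ to $w^e$ modulo $\overline M$. By compactness some surjective endomorphism takes $w$ to $w^e$, and it is an automorphism because $\widehat F$ is Hopfian. Thus the homomorphism $\Theta\to\widehat\Z^\times$ is onto. Since $\Theta_N$ has finite index in $\Theta$, the lemma follows.
\end{proof}

We need some terminology from \cite{CM}. Let $V$ be a non-abelian free group of finite rank, and let $\partial V$ be the space of ends of its Cayley tree. A {\it line} is the pair of ends of the axis of a non-trivial element; we also view it as a geodesic in the tree. A {\it pattern} is a $V$-invariant set of lines with finitely many orbits. Each edge lies on finitely many lines of a pattern, and distinct lines have overlaps of bounded length. The {\it decomposition space} is obtained from $\partial V$ by identifying the two ends of each line of the pattern. The pattern is {\it rigid} if this space is connected and remains so after the removal of any one or two points.

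A {\it cut} is a locally constant function $h:\partial V\to\Ft$. It {\it separates} a line if it takes different values at its ends. The finite set of lines of the pattern separated by $h$ is denoted by $\delta h$.

Suppose that $F$ is non-abelian and that $w$ lies in no proper free factor. We use the JSJ decomposition of $F$ relative to $w$, in the form given by Cashen \cite[Theorem 4.25]{Ca}, which builds on work of Bowditch \cite{Bo} and Otal \cite{Ot}. If $w$ does not already lie in a cyclic vertex group, we add a vertex for its root. The result is an action of $F$ on a bipartite tree $T$, with finitely many orbits of edges and infinite cyclic edge stabilizers, having the following properties.

\begin{itemize}
\item[(J1)] The vertices of one kind, called {\it cyclic}, have distinct maximal cyclic stabilizers. We identify them with the corresponding lines. They include the translates of the axis of $w$, called the {\it $w$-lines}.
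\item[(J2)] Every other vertex $v$ has a finitely generated non-abelian stabilizer $F_v$, and its neighbours form a pattern $\cL_v$ for $F_v$. Either this pattern is rigid, or $F_v$ is the fundamental group of a compact surface whose boundary subgroups are the stabilizers of the edges at $v$. We call $v$ a {\it rigid vertex} or a {\it surface vertex} accordingly.
\item[(J3)] A cyclic vertex other than a $w$-line has valency at least two. If its valency is two, then at least one of its neighbours is rigid.
\end{itemize}

For a cut $h$ of $\partial F$, the set $\delta h$ refers to the pattern of all cyclic vertices. Note that $\delta h\cap\cL_v$ never consists of exactly one line: the decomposition space at $v$ is rigid or a circle, so it has no cut point.

In the next two lemmas we fix a rigid pattern for a free group $V$. Rigidity implies that
\begin{equation}\label{three}
|\delta h|\ge3\quad\text{for every non-constant cut }h .
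\end{equation}
By Whitehead's lemma (see \cite{St}) we can choose the basis of $V$ so that the Whitehead graph is connected and has no cut vertex. This means that, if any one branch at a vertex of the Cayley tree is discarded, the other branches are still linked together by lines through that vertex. Consequently, {\it if no line of $\delta h$ has both ends in a given half-tree, then $h$ is constant on the ends of that half-tree}. Indeed, otherwise consider a deepest vertex of the half-tree beyond which $h$ is not constant.

Given a cut $h$ and a vertex $o$, let $H(h,o)$ be the smallest subtree containing $o$ such that $h$ is constant on the ends of each component of its complement. It is finite, and every line of $\delta h$ meets it.

\begin{lemma}\label{peel}
For every $n$ there is $R$ with the following property. Suppose that each ball of radius $2R$ meets at most $n$ lines of $\delta h$. Let $\rho$ be the greatest distance from $o$ to a vertex of $H(h,o)$, and assume that $\rho>R$. Then there is a non-constant cut $h_1$ such that
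\begin{itemize}
\item[(a)] $H(h+h_1,o)$ is properly contained in $H(h,o)$;
\item[(b)] with at most one exception, the lines of $\delta h_1$ belong to $\delta h$, meet a common ball of radius $2R$, and lie at distance greater than $\rho-R$ from $o$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $D$ be an integer exceeding the length of every overlap of distinct lines. By the side branches of a segment we mean the components of its complement attached at its interior vertices.

We claim that there is $R_1>D$ with the following property. If $\sigma$ is a segment of length $2R_1$ and no line of $\delta h$ has an end in a side branch of $\sigma$, then $h$ takes only one value on the side branches attached within distance $D$ of the midpoint. We know that $h$ is constant on each side branch. If no $R_1$ existed, we could translate the midpoints of longer and longer counterexamples to the identity and pass to a limit. This would give two ends $\xi,\eta$ and a non-constant function on $\partial V\setminus\{\xi,\eta\}$ that is constant on each side branch of the geodesic $(\xi,\eta)$ and separates no line. The images of $\xi$ and $\eta$ would then disconnect the decomposition space, a contradiction.

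Put $R=2R_1(2n+1)$. Choose $x\in H(h,o)$ at distance $\rho$ from $o$, and let $y$ be the vertex of $[o,x]$ at distance $R$ from $x$. A line of $\delta h$ with an end beyond $y$, as seen from $o$, either passes through $y$ or meets $H(h,o)$ beyond $y$. So it meets the ball of radius $2R$ about $x$. Hence at most $2n$ ends of lines of $\delta h$ lie beyond $y$, and $[y,x]$ contains a segment $\sigma$ to which the claim applies. Adding a constant to $h$, we can assume that $h$ vanishes on the side branches attached within distance $D$ of the midpoint of $\sigma$.

Let $\varepsilon$ be the edge of $\sigma$ leading from the midpoint away from $o$. Let $h_1$ agree with $h$ beyond $\varepsilon$ and vanish elsewhere. It is not constant, because $h$ is not constant beyond $x$. Since $h+h_1$ vanishes beyond $\varepsilon$, we have (a). A line of $\delta h_1$ that contains $\varepsilon$ must follow $\sigma$ for at least $D$ edges, so there is at most one such line. The other lines of $\delta h_1$ lie entirely beyond $\varepsilon$, and (b) follows.
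\end{proof}

Call a set $Z$ of lines {\it closed} if there is no cut $h$ for which $\delta h\setminus Z$ consists of exactly one line. By (\ref{three}), a set with at most one element is closed. The next lemma is related to a theorem of Wilton \cite{Wi}, according to which a rigid pattern remains freely indecomposable when one orbit of lines under a suitable subgroup of finite index is deleted.

\begin{lemma}\label{sparse}
{\rm (a)} Every finite set of lines is contained in a finite closed set.

{\rm (b)} Let $Z$ be finite and closed, and let $V_1$ have finite index in $V$. Then $V_1$ has a subgroup $K$ of finite index such that, for any line $\lambda$, every cut $h$ with $\delta h\subseteq KZ\cup\{\lambda\}$ is a sum of cuts $h_i$ with $\delta h_i\subseteq k_iZ$ for some $k_i\in K$.

{\rm (c)} There is a subgroup $V_0$ of finite index in $V$ such that, for any lines $\lambda,\mu$, every cut $h$ with $\delta h\subseteq V_0\mu\cup\{\lambda\}$ is constant.
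\end{lemma}
\begin{proof}
(a) Given a finite set $Z_0$, adjoin to it all lines $\lambda$ such that $\delta h\setminus Z_0=\{\lambda\}$ for some $h$. Adding cuts shows that the resulting set is closed. Let the ball of radius $r$ about $o$ meet every line of $Z_0$, and apply Lemma \ref{peel} to such an $h$, with $n=|Z_0|+1$. If $\rho>R+r$, then $|\delta h_1|\le2$, contrary to (\ref{three}). So $\lambda$ meets the ball of radius $R+r$ about $o$. This leaves finitely many possibilities.

(b) Take $R$ from Lemma \ref{peel} with $n=|Z|+1$. We first choose $K$ so that the lines of $KZ$ meeting any given ball of radius $2R$ belong to a single translate $kZ$, with $k\in K$.

Let $B$ be a ball that meets all lines of $Z$ and outside which their rays are more than $8R$ apart. Take the $4R$-neighbourhood of the union of $B$ and these lines. Close up each line into a loop, far from $B$, by a long translation along it belonging to $V_1$. This gives a finite graph immersed in the quotient of the tree by $V_1$. By M.~Hall's theorem \cite{Ha} it embeds in a finite cover of that quotient. Let $K$ be the group of the cover. Distinct lines of $KZ$ now come within distance $4R$ of each other only near a translate $kB$, and then both belong to $kZ$. If the loops are long enough, these translates of $B$ are far apart along each line. So $K$ has the desired property.

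Choose $o$ on $\lambda$ and use induction on the size of $H(h,o)$. If $\rho\le R$, then $\delta h\subseteq kZ\cup\{\lambda\}$ for some $k$. Hence $\delta h\subseteq kZ$, since $kZ$ is closed. If $\rho>R$, take $h_1$ from Lemma \ref{peel}. The non-exceptional lines of $\delta h_1$ avoid $o$, so they differ from $\lambda$ and lie in one translate $kZ$. As $kZ$ is closed, $\delta h_1\subseteq kZ$. Now apply induction to $h+h_1$.

(c) Apply (b) to $Z=\{\mu\}$ for one line $\mu$ from each orbit. Let $V_0$ be a normal subgroup of finite index contained in all the resulting subgroups, and use (\ref{three}).
\end{proof}

We return to $F$ and $T$. For an edge $\varepsilon$ of the Cayley tree of $F$, let $Z(\varepsilon)$ be the set of $w$-lines containing it.

\begin{lemma}\label{far}
Let $\gamma\ne1$ fix a vertex $v_0$ of $T$ that is either rigid, or cyclic of valency at least three and not a $w$-line. For every edge $\varepsilon$ sufficiently far from the axis of $\gamma$, there is a subgroup $K$ of finite index in $F$ such that
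\begin{equation}\label{star}
\begin{minipage}{0.8\textwidth}
if all $w$-lines separated by a cut $h$ belong to $KZ(\varepsilon)$, then $h$ does not separate the axis of $\gamma$.
\end{minipage}
\end{equation}
\end{lemma}
\begin{proof}
Let $T_0$ be the smallest subtree of $T$ containing $v_0$ and $Z(\varepsilon)$. Let $Z_0$ be the set of neighbours of $v_0$ in $T_0$. As there are finitely many orbits of edges $\varepsilon$, there is a constant $C$ such that every cyclic vertex on a geodesic of $T$ between two elements of $Z(\varepsilon)$ is a line passing within distance $C$ of $\varepsilon$. If $|Z_0|\ge2$, then $v_0$ and all elements of $Z_0$ lie on such geodesics. So if $v_0$ is cyclic, we can assume that $|Z_0|\le1$.

Suppose that $v_0$ is rigid, and put $V=F_{v_0}$. We claim that, for $\varepsilon$ far from the axis, there are a subgroup $K'$ of finite index in $V$ and a $K'$-invariant set $\Lambda$ with $Z_0\subseteq\Lambda\subseteq\cL_{v_0}$ such that, for every cut $h$,
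\begin{equation}\label{Lam}
\begin{minipage}{0.8\textwidth}
the number of lines of $\delta h\cap\cL_{v_0}$ outside $\Lambda$ is not $1$, and it is not $0$ if $h$ separates the axis of $\gamma$.
\end{minipage}
\end{equation}
For a cut $h$ of $\partial V$, the elements $v\in V$ such that $vh$ separates the axis form finitely many cosets $\langle\gamma\rangle v$, because the axis must meet $vH(h,1)$. We use this remark twice.

First we find a finite closed set $Z_1\supseteq Z_0$ such that no cut of $\partial V$ with $\delta h\subseteq Z_1$ separates the axis. If $|Z_0|\le1$, take $Z_1=Z_0$. The edges $\varepsilon$ with $|Z_0|\ge2$ lie within distance $C$ of lines of $\cL_{v_0}$, and so form finitely many $V$-orbits. For them choose $Z_1$ equivariantly by Lemma \ref{sparse}(a). Only finitely many cuts satisfy $\delta h\subseteq Z_1$. By the remark, the edges for which one of these cuts separates the axis form finitely many $\langle\gamma\rangle$-orbits. We exclude them by taking $\varepsilon$ far from the axis.

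Next, $\langle\gamma\rangle$ is closed in the profinite topology. Hence, again by the remark, there is $V_1$ of finite index in $V$ such that no $V_1$-translate of one of these cuts separates the axis. Take $K'\le V_1$ from Lemma \ref{sparse}(b) and put $\Lambda=K'Z_1$. Then (\ref{Lam}) holds.

We now choose $K$. Finitely generated subgroups of $F$ are closed in the profinite topology \cite{Ha}. So there is a normal subgroup $K$ of finite index with the following properties:
\begin{itemize}
\item $K\cap V\le K'$ if $v_0$ is rigid;
\item $K\cap F_v$ has the property in Lemma \ref{sparse}(c) for every rigid $v$;
\item the map $T\to T/K$ is injective on $T_0$ and on the set of edges at each cyclic vertex.
\end{itemize}
Replace $K$ by the subgroup corresponding to a finite cover of large girth of the graph $T/K$. The listed properties persist. We can thus assume that the vertices of $T/K$ within distance $8$ of the image of $T_0$ span a tree.

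Suppose that $h$ violates (\ref{star}). We will construct an infinite path without backtracking in $T$, starting at $v_0$, all of whose cyclic vertices belong to $\delta h$. This is impossible, as $\delta h$ is finite.

The {\it depth} of a vertex of $T$ is the distance from its image in $T/K$ to the image of $T_0$. An edge at a vertex of depth $1,2,3$ or $4$ is {\it inward} if it leads to smaller depth. All inward edges at such a vertex have the same image in $T/K$. An edge at a vertex of $Kv_0$ is inward if its image lies in that of $T_0$. A {\it junction} is a rigid vertex or a cyclic vertex of valency at least three.

At a surface vertex we continue along any other line of $\delta h$, and at a cyclic vertex of valency two along the other edge. At a junction we continue along an edge that is not inward, as follows.
\begin{itemize}
\item At a cyclic junction of positive depth or in $Kv_0$ there is at most one inward edge. So we can avoid both it and the edge of arrival.
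\item At a rigid junction of positive depth, Lemma \ref{sparse}(c) supplies a line of $\delta h$ that is neither the line of arrival nor inward.
\item At a rigid junction $kv_0$ we choose a new line of $\delta h$ outside $k\Lambda$. By (\ref{Lam}) this is possible at the start, and later provided that the line of arrival is outside $k\Lambda$.
\end{itemize}

It remains to check that no other situation arises. Consider the part of the path from a junction $p$ to the next junction or $w$-line. By (J3) it has length at most four and passes through at most one surface vertex. Its image in $T/K$ can turn back only at that surface vertex. If it does, then it retraces its steps. It therefore ends at a vertex of $Kp$, entered by an edge in the $K$-orbit of the edge by which $p$ was left. If it does not turn back and $p$ has depth at most four, then the depth increases at every step. If $p$ has depth at least five, then the depth stays positive.

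Thus the path meets a vertex of depth zero only when it returns from $Kv_0$ to $Kv_0$ in the manner described. In the rigid case the line of arrival at $kv_0$ is then outside $k\Lambda$, since $\Lambda$ is $(K\cap V)$-invariant. Moreover the path meets no $w$-line, because the $w$-lines in $\delta h$ have depth zero. So the construction never stops.
\end{proof}

Property (\ref{star}) passes to subgroups of $K$, and it also holds for the $K$-translates of the axis. We next convert it into a relation in homology. We regard lines as locally finite chains in the Cayley tree with coefficients in $\Ft$. The proof uses the known residual finiteness of finitely presented modules over $\Ft[M]$, for $M$ free (cf.\ \cite{Le}); we include the argument.

\begin{lemma}\label{chain}
Assume {\rm(\ref{star})}, and let $M$ have finite index in $K$. Then the sum of the distinct $M$-translates of the axis of $\gamma$ equals the sum of a set of $w$-lines that is disjoint from $KZ(\varepsilon)$ and is stabilized by a subgroup of finite index in $M$.
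\end{lemma}
\begin{proof}
Let $\cL'$ be the set of $w$-lines outside $KZ(\varepsilon)$. For an edge $\eta$, let $n(\eta)$ be the number of $M$-translates of the axis containing $\eta$. Let $A$ be the $\Ft[M]$-module spanned by $\cL'$ and a fixed vector $z$, subject to the relations
$$
\sum_{\lambda\in\cL',\ \eta\subset\lambda}\lambda=n(\eta)z\qquad\text{for all edges }\eta .
$$
It is finitely presented.

Suppose that $z=0$ in $A$. Then some finite set of edges has an even number of elements on every line of $\cL'$, and an odd number on some $M$-translate of the axis. Counting modulo $2$ the elements of this set on each ray from the identity gives a cut contradicting (\ref{star}). So $z\ne0$.

Take a finite presentation of $A$ with $z$ among the generators. Let $A_0$ be the finite subspace spanned by the translates of the generators by a ball in $M$, large enough to contain all elements occurring in the relations. Each free generator $x$ of $M$ defines an isomorphism $A_0\cap x^{-1}A_0\to xA_0\cap A_0$. Extend it to an automorphism of $A_0$. This makes $A_0$ an $M$-module in which the relations hold, so we get a homomorphism $A\to A_0$ that does not kill $z$. Hence there is a linear functional $\varphi$ on $A$ with $\varphi(z)=1$ that is fixed by a subgroup of finite index. The lines $\lambda\in\cL'$ with $\varphi(\lambda)=1$ form the required set.
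\end{proof}

\begin{lemma}\label{mult}
Let $\gamma$ be as in Lemma \ref{far}, and let $K_*$ be a normal subgroup of finite index in $F$. There are an invariant subgroup $N\le K_*$ and an integer $m\ge1$, with $\gamma^m\in K_*$, such that every $\theta\in\Theta_N$ satisfies
\begin{equation}\label{alpha}
\theta(\gamma^m)_2=x(\gamma^m)^\alpha x^{-1}\quad\text{for some }\alpha\in\Z_2,\ x\in\overline{K_*}.
\end{equation}
\end{lemma}
\begin{proof}
The conclusion of Lemma \ref{far} depends only on the axis, and it is all that we use. So we can replace $\gamma$ by its root. Let $W$ be the $r$-neighbourhood of the axis, and let $E$ be the set of edges leaving $W$. For large $r$, Lemma \ref{far} applies to all edges of $E$. These form finitely many $\langle\gamma\rangle$-orbits. We can therefore choose an invariant subgroup $K\le K_*$ satisfying (\ref{star}) for every $\varepsilon\in E$.

Write $K\cap\langle\gamma\rangle=\langle\gamma^m\rangle$, and let $Y$ be the quotient of the Cayley tree by $K$. By Hall's theorem we can also assume that $(W\cup E)/\langle\gamma^m\rangle$ embeds in $Y$. Let $Y_0$ be obtained from $Y$ by deleting the images of the edges in $E$. Then $W/\langle\gamma^m\rangle$ is a component of $Y_0$.

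Choose an invariant subgroup $N\le K^2[K,K]$. Let $\theta\in\Theta_N$ and put $g=\theta(\gamma^m)\in\overline K$. Let $M\le K$ be any invariant subgroup, and let $Y_M$ be the corresponding cover of $Y$. Let $s$ be the order of $\gamma^m$ modulo $M$, which is also the order of $g$ modulo $\overline M$. We claim that the cycle in $H_1(Y_M;\Ft)=H_1(\overline M;\Ft)$ given by $g^s$ involves no image of an edge in $KE$.

Fix $\varepsilon\in E$. By Lemma \ref{chain} there is an invariant subgroup $M'\le M$ such that the transfer of the class of $\gamma^{ms}$ to $H_1(M';\Ft)$ is a sum of classes of elements $fu^jf^{-1}$. Here $u$ is the root of $w$, the integer $j$ is the order of $u$ modulo $M'$, and each line $f\cdot\mathrm{axis}(w)$ lies outside $KZ(\varepsilon)$. Shrinking $M'$, we can assume that $u^j$ is a power of $w$. Since $e(\theta)$ is odd, $\theta$ takes the class of $fu^jf^{-1}$ to that of $f'u^jf'^{-1}$, where $f'\in F$ is congruent to $\theta(f)$ modulo $\overline{M'}$. As $f'\in Kf$, the new line is again outside $KZ(\varepsilon)$. So it contains no edge of $K\varepsilon$. Now $\theta$ commutes with transfer, and the transfer of a cycle is its full preimage. This proves the claim.

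Let $t$ be the image of $g$ in $K/M$, which acts freely on $Y_M$. The cycle given by $g^s$ has the form $(1+t+\dots+t^{s-1})\pi$, where $\pi$ is a path from the base vertex $y$ to $ty$. Let $\pi_E$ be the part of this chain consisting of images of edges in $KE$. By the claim and the freeness of the action, $\pi_E=(1+t)\beta$ for a chain $\beta$ of such edges.

Collapse each component of the preimage of $Y_0$ to a point. In the resulting graph $\partial\pi_E=(1+t)y$, so the $0$-chain $y+\partial\beta$ is fixed by $t$. It has an odd number of terms. Hence the $2$-part of $t$ stabilizes a component of the preimage of $Y_0$.

This holds for every $M$. By compactness, $g_2$ is conjugate in $\overline K$ into the closure of the fundamental group of a component of $Y_0$. To identify the component, count modulo $2$ the passages through one edge of the circuit in $W/\langle\gamma^m\rangle$. This homomorphism $\overline K\to\Ft$ vanishes on the groups of the other components. It is non-zero on $\gamma^m$, and hence on $g_2$, since $N\le K^2[K,K]$. Thus $g_2$ is conjugate in $\overline K$ into $\overline{\langle\gamma^m\rangle}$, as required.
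\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $w$ be a non-trivial word, and let $F_0$ be the smallest free factor of $F$ containing it. The following are equivalent.
\begin{itemize}
\item[(i)] The word $w$ is rational.
\item[(ii)] The word $w$ is of surface type.
\item[(iii)] Either $F_0$ is cyclic, or the JSJ decomposition of $F_0$ relative to $w$ has no rigid vertex.
\end{itemize}
\end{theorem}
\begin{proof}
If (iii) holds, then a circle, or the graph of spaces of the decomposition, is a complex as in (ii). By Lemma \ref{easy}, (ii) implies (i). Passing to $F_0$ does not affect rationality. So assume that $F=F_0$ is non-abelian, that $w$ is rational, and that $T$ has a rigid vertex. We seek a contradiction.

Choose a shortest path in $T$ from a $w$-line to a rigid vertex $v$. All its other non-cyclic vertices are surface vertices. Let $a$ generate the stabilizer of its last edge, let $b\in F_v$ not commute with $a$, and put $c=[a,b]$. By Hall's theorem there are subgroups $K_1$ and $K_2$ of finite index in $F$, with free bases containing $\{a,b\}$ and $\{a,c\}$ respectively. Similarly, for each surface vertex on the path choose a connected orientable cover $\Sigma$ of its surface, of degree at most two, and a subgroup $K_\Sigma$ of finite index in $F$ having $\pi_1(\Sigma)$ as a free factor. Let $K_*$ be a normal subgroup of finite index contained in all these subgroups.

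For the orbit of $w$-lines we select the element $w$. For every other orbit of cyclic vertices we select an element that fixes a vertex of that orbit and satisfies the hypothesis of Lemma \ref{far}. This is possible by (J3). We also select $b,ab,c$ and $ac$. By Lemma \ref{mult} there is an invariant subgroup $N\le K_*$ such that every $\theta\in\Theta_N$ satisfies (\ref{alpha}) for each selected element $\gamma$, with some $\alpha=\alpha(\gamma)$. For $\gamma=w$ this is immediate, with $\alpha(w)$ the component of $e(\theta)$ in $\Z_2$. By Lemma \ref{auto} we can fix $\theta$ with $\alpha(w)\ne1$.

Let $K_*\le K\le F$. Suppose that $g\in K$ has a non-trivial power in common with a conjugate of a selected element $\gamma$. Then $\theta$ multiplies the class of $g$ in $H_1(K;\Z_2)$ by $\alpha(\gamma)$. This follows from (\ref{alpha}), since $\theta$ is trivial modulo $\overline{K_*}$ and the homology group is torsion-free. In particular, each cyclic vertex has a multiplier attached to its orbit.

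Consider a surface vertex on the path. The classes of the boundary components of $\Sigma$ in $H_1(K_\Sigma;\Z_2)$ have sum zero, and every linear relation between them is a multiple of this one. Applying $\theta$, we see that their multipliers are all equal. So all cyclic vertices adjacent to this surface vertex have the same multiplier. Moving along the path, we conclude that $a$ has multiplier $\alpha=\alpha(w)$.

The classes of $a$ and $b$ are independent in $H_1(K_1;\Z_2)$, and their sum is the class of $ab$. Hence $\alpha(b)=\alpha(ab)=\alpha$. The same argument in $K_2$ gives $\alpha(c)=\alpha$.

Finally, let $P$ be the largest pro-$2$ quotient of $\overline{K_1}$ that is nilpotent of class at most two. The image of $c$ in $P$ is central and of infinite order. Bilinearity of the commutator shows that $\theta$ raises it to the power $\alpha^2$, while (\ref{alpha}) shows that this exponent is $\alpha(c)=\alpha$. Thus $\alpha^2=\alpha$. Since $\alpha$ is a unit, $\alpha=1$. This contradiction completes the proof.
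\end{proof}

In view of \cite[Lemma 2]{GS}, the theorem has the following consequence. It also shows that no further words can be reached by establishing rationality.

\begin{corollary}
If a word $w$ of surface type has at most $m$ values in a residually finite group $G$, then the order of $w(G)$ is bounded in terms of $m$.
\end{corollary}

\begin{corollary}
There is an algorithm that decides whether a given word is rational.
\end{corollary}
\begin{proof}
Search through the finite groups for a failure of rationality. In parallel, enumerate the complexes $S$ and the isomorphisms from $\pi_1(S)*F_1$ to $F$, with $F_1$ free, looking for one that shows $w$ to be of surface type. By Theorem \ref{main} exactly one of the searches succeeds.
\end{proof}

\begin{corollary}
Let $k\ge2$. The proportion of rational words among the cyclically reduced words of length $n$ in $k$ variables tends to zero as $n\to\infty$. Moreover, there are weakly rational words in $k$ variables that are not rational.
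\end{corollary}
\begin{proof}
Cashen and Manning \cite{CMa} showed that, if a cyclically reduced word contains every reduced word of length three as a subword, then the translates of its axis form a rigid pattern. Such a word lies in no proper free factor and its JSJ decomposition has a rigid vertex, so it is not rational. The proportion of words with this property tends to $1$.

We can choose such a word in which the exponent sum of $x_1$ is $1$. Setting the other variables equal to $1$ shows that it takes every value in every group. Hence it is weakly rational.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} C. Acciarri and P. Shumyatsky, Varieties of groups and the problem on conciseness of words, Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 27} (2026), 843--863.
\bibitem{AV} A. Amit and U. Vishne, Characters and solutions to equations in finite groups, J. Algebra Appl. {\bf 10} (2011), 675--686.
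\bibitem{Bo} B. H. Bowditch, Cut points and canonical splittings of hyperbolic groups, Acta Math. {\bf 180} (1998), 145--186.
\bibitem{Ca} C. H. Cashen, Splitting line patterns in free groups, Algebr. Geom. Topol. {\bf 16} (2016), 621--673.
\bibitem{CM} C. H. Cashen and N. Macura, Line patterns in free groups, Geom. Topol. {\bf 15} (2011), 1419--1475.
\bibitem{CMa} C. H. Cashen and J. F. Manning, Virtual geometricity is rare, LMS J. Comput. Math. {\bf 18} (2015), 444--455.
\bibitem{GS} R. Guralnick and P. Shumyatsky, On rational and concise words, J. Algebra {\bf 429} (2015), 213--217.
\bibitem{Ha} M. Hall, Jr., Coset representations in free groups, Trans. Amer. Math. Soc. {\bf 67} (1949), 421--432.
\bibitem{HMP} L. Hanany, C. Meiri and D. Puder, Some orbits of free words that are determined by measures on finite groups, J. Algebra {\bf 555} (2020), 305--324.
\bibitem{Ho} K. Honda, On commutators in finite groups, Comment. Math. Univ. St. Pauli {\bf 2} (1953), 9--12.
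\bibitem{Iv} S. V. Ivanov, P. Hall's conjecture on the finiteness of verbal subgroups, Soviet Math. (Iz. VUZ) {\bf 33} (1989), no. 6, 59--70.
\bibitem{Le} J. Lewin, Free modules over free algebras and free group algebras: the Schreier technique, Trans. Amer. Math. Soc. {\bf 145} (1969), 455--465.
\bibitem{LS} M. W. Liebeck and A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, J. Algebra {\bf 276} (2004), 552--601.
\bibitem{Lu} A. Lubotzky, Images of word maps in finite simple groups, Glasg. Math. J. {\bf 56} (2014), 465--469.
\bibitem{Ot} J.-P. Otal, Certaines relations d'\'equivalence sur l'ensemble des bouts d'un groupe libre, J. London Math. Soc. (2) {\bf 46} (1992), 123--139.
\bibitem{St} J. R. Stallings, Whitehead graphs on handlebodies, in: Geometric Group Theory Down Under, de Gruyter, Berlin, 1999, 317--330.
\bibitem{Wi} H. Wilton, One-ended subgroups of graphs of free groups with cyclic edge groups, Geom. Topol. {\bf 16} (2012), 665--683.
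\end{thebibliography}

\end{document}
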